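\documentclass[reqno,centertags,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Sine kernel asymptotics on the scale $1/n$\\ for general measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study when the Christoffel-Darboux kernel of a compactly supported measure, singular or not, has sine kernel asymptotics on the scale $1/n$. If the zeros of the orthogonal polynomials have a limiting distribution then, up to a Lebesgue null set, this happens exactly at the points where all tangent measures are multiples of Lebesgue measure. Locally uniform asymptotics are equivalent to the uniform version of this condition. In particular, the M\'at\'e-Nevai-Totik asymptotics hold almost everywhere on the set where the weight is positive, with no regularity or Szeg\H{o} condition. For decaying perturbations of the free Jacobi matrix we give a necessary and sufficient condition at each point, and we find the exact sparseness condition in Breuer's theorem on sparse perturbations.
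\end{abstract}
\sloppy

\section{Introduction}

Throughout the paper $\mu$ is a probability measure on $\bbR$ whose support is compact and infinite, and $w$ is the density of its absolutely continuous part. We write $p_0,p_1,\ldots$ for its orthonormal polynomials, $\nu_n$ for the normalized counting measure of the zeros of $p_n$, and
\[
K_n(x,y)=\sum_{j=0}^{n-1}p_j(x)p_j(y)
\]
for the Christoffel-Darboux (CD) kernel. Our subject is the bulk universality limit
\begin{equation}\label{univ}
\lim_{n\to\infty}\frac{K_n(x+\frac an,x+\frac bn)}{K_n(x,x)}=\frac{\sin(\pi\rho(x)(b-a))}{\pi\rho(x)(b-a)}.
\end{equation}
Here $0<\rho(x)<\infty$, and the convergence is always meant to be uniform for $a,b$ in compact subsets of $\bbC$. This limit governs the local eigenvalue statistics of unitary ensembles, and it implies that the zeros of $p_n$ near $x$ have asymptotic spacing $1/(n\rho(x))$ (see \cite{Freud,LeLu,SimonCD}). If $\nu_n$ has a weak limit $\nu$, the density of states, one therefore expects $\rho(x)$ to be $\nu'(x)$, the derivative at $x$ of the distribution function of $\nu$.

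For measures with an absolutely continuous part, \eqref{univ} is tied to the relation
\begin{equation}\label{mnt}
\lim_{n\to\infty}\frac{K_n(x,x)}{n}=\frac{\nu'(x)}{w(x)}.
\end{equation}
M\'at\'e, Nevai and Totik \cite{MNT} and Totik \cite{Totik00} proved \eqref{mnt} for regular measures, almost everywhere on any interval where $\log w$ is integrable. After Lubinsky's work \cite{Lub1}, the limit \eqref{univ} was obtained under the same hypotheses \cite{Findley,Totik09}; see also \cite{SimonExt}. Avila, Last and Simon \cite{ALS} expressed the hope that \eqref{mnt} holds a.e.\ on $\{w>0\}$ whenever $\nu$ exists, and they proved both \eqref{univ} and \eqref{mnt} for ergodic Jacobi matrices.

Breuer \cite{Breuer} discovered that \eqref{univ} can also hold for purely singular measures. His examples are given by their Jacobi parameters, the coefficients in
\begin{equation}\label{rec}
zp_j(z)=a_{j+1}p_{j+1}(z)+b_{j+1}p_j(z)+a_jp_{j-1}(z),\qquad j\ge0,
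\end{equation}
where $a_0=1$ and $p_{-1}=0$. He takes $v_j\to0$ and
\begin{equation}\label{sparse}
a_n\equiv1,\qquad b_{N_j}=v_j,\qquad b_n=0\ \text{ for }n\notin\{N_1<N_2<\cdots\},
\end{equation}
and shows that
\begin{equation}\label{free}
\text{\eqref{univ} holds with }\ \rho(x)=\rho_0(x)=\frac1{\pi\sqrt{4-x^2}}
\end{equation}
at every $x\in(-2,2)$, provided that each $N_{j+1}$ exceeds a non-explicit function of $N_1,\ldots,N_j$ which depends on the sequence $\{v_j\}$.

The shape of the limit, as opposed to its scale, is now well understood. Put $I(x,r)=(x-r,x+r)$. We say that $\mu$ is \emph{flat} at $x$ if $x\in\supp\mu$ and
\begin{equation}\label{flat}
\lim_{r\downarrow0}\frac{\mu((x+ar,x+br))}{\mu(I(x,r))}=\frac{b-a}2\qquad\text{for all real }a<b,
\end{equation}
that is, if the tangent measures of $\mu$ at $x$ are the multiples of Lebesgue measure. It is \emph{uniformly flat} on $X\subset\supp\mu$ if each of these limits is uniform in $x\in X$. Extending work of Eichinger, Luki\'c and Simanek \cite{ELS}, Eichinger, Luki\'c and Woracek \cite[Theorem 1.2]{ELW} proved that flatness at $x$ is equivalent to a sine kernel limit on a scale that is a regularly varying function of $K_n(x,x)$, together with $K_{n+1}(x,x)/K_n(x,x)\to1$. Their theorem does not say how this scale depends on $n$. As is stressed in \cite{ELS}, that is a separate, non-local question.

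The purpose of this paper is to answer that question. Let
\[
F_D=\{v\in\bbR:\ \mu(I(v,2s))\le D\mu(I(v,s))\text{ for all }s>0\}.
\]
We say that $\mu$ is \emph{doubling near} $x$ if $x$ is an interior point of some $F_D$.

\begin{theorem}\label{thm1}
Let $\mu$ be any probability measure with compact, infinite support.
\begin{enumerate}
\item[(i)] If \eqref{univ} holds at $x$, then $\mu$ is flat at $x$.
\item[(ii)] Lebesgue almost every point $x$ at which $\mu$ is flat has the following property. Whenever $\nu_n\to\nu$ weakly along a subsequence, $\rho(x)=\nu'(x)$ exists and lies in $(0,\infty)$, and along that subsequence we have \eqref{univ} and
\begin{equation}\label{chr}
K_n(x,x)\,\mu(I(x,1/n))\to2\rho(x).
\end{equation}
\item[(iii)] If $\mu$ is flat at $x$ and doubling near $x$, then $x$ has the property in {\rm(ii)}.
\item[(iv)] Suppose that $\nu_n\to\nu$, and let $U$ be an open interval. Then \eqref{univ} holds uniformly on compact subsets of $U$, with a positive continuous $\rho$, if and only if $\mu$ is uniformly flat on compact subsets of $U$. In that case $\rho=\nu'$ on $U$.
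\end{enumerate}
\end{theorem}

\begin{remark*}
Thus, when the density of states exists, the set where \eqref{univ} holds and the set where $\mu$ is flat differ by a Lebesgue null set. The exceptional set in (ii) cannot be dispensed with, even if $a_n\to1$ and $b_n\equiv0$; an example is given at the end of Section 4. Part (i) is a variant of the necessity statement in \cite{ELW}, where flatness of Breuer's examples was already deduced. The new content is in (ii)--(iv).
\end{remark*}

For decaying perturbations of the free parameters there is a criterion with no exceptional points. Let $q_j$ be the second kind polynomials, which solve \eqref{rec} with $q_{-1}=-1$ and $q_0=0$.

\begin{theorem}\label{thm2}
\begin{enumerate}
\item[(i)] Let $a_n\to1$, $b_n\to0$ and $x\in(-2,2)$. Then \eqref{free} holds at $x$ if and only if
\begin{equation}\label{crit}
\lim_{n\to\infty}\frac1{n^2}\sum_{0\le j<k<n}\big(p_j(x)q_k(x)-p_k(x)q_j(x)\big)^2=\frac1{4-x^2}.
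\end{equation}
\item[(ii)] If $\sum_{k=n}^{2n}(|a_k-1|+|b_k|)\to0$, then \eqref{free} holds uniformly on compact subsets of $(-2,2)$.
\item[(iii)] Let $c_k\ge0$, $c_k\to0$ and $\sum_{k=n}^{2n}c_k\not\to0$. For every $x\in(-2,2)$ there are Jacobi parameters with $a_k\equiv1$ and $|b_k|\le c_k$ for which \eqref{free} fails at $x$.
\end{enumerate}
\end{theorem}

Our first corollary is the sharp form of the theorem of \cite{Breuer}. For instance, $N_{j+1}\ge1.01\,N_j$ is sparse enough, however slowly $v_j$ decays.

\begin{corollary}\label{cor1}
For an increasing sequence $\{N_j\}$ of positive integers the following are equivalent:
\begin{enumerate}
\item[(a)] for every real sequence $v_j\to0$, the measure given by \eqref{sparse} satisfies \eqref{free} at every $x\in(-2,2)$;
\item[(b)] $\sup_n\#\{j:\ n\le N_j\le2n\}<\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
Under (b), Theorem \ref{thm2}(ii) applies. If (b) fails, choose disjoint intervals $[n_l,2n_l]$ containing $M_l\to\infty$ of the sites $N_j$. Put $c_k=1/M_l$ at these sites and $c_k=0$ elsewhere, and use Theorem \ref{thm2}(iii).
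\end{proof}

The second corollary confirms the expectation of \cite{ALS}.

\begin{corollary}\label{cor2}
For every $\mu$ and almost every $x$ with $w(x)>0$,
\[
0<\liminf_{n\to\infty}\frac{K_n(x,x)}n\le\limsup_{n\to\infty}\frac{K_n(x,x)}n<\infty.
\]
If $\nu_n\to\nu$, then \eqref{mnt}, and \eqref{univ} with $\rho=\nu'$, hold for almost every such $x$.
\end{corollary}

\begin{proof}
At almost every such point $\mu'(x)=w(x)\in(0,\infty)$. There $\mu$ is flat and \eqref{chr} is the same as \eqref{mnt}. The bounds follow because every subsequence of $\{\nu_n\}$ has a weakly convergent subsequence.
\end{proof}

The limit \eqref{univ} cannot hold at an atom \cite{BLS}. Nevertheless, if we ask for it only almost everywhere, the singular continuous measures of \cite{Breuer} can be replaced by discrete ones.

\begin{corollary}\label{cor3}
There is a pure point measure with support $[-2,2]$ that satisfies \eqref{free} at Lebesgue almost every $x\in(-2,2)$.
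\end{corollary}

\begin{proof}
Take $N_j=j!$ and $v_j=j^{-1/2}$ in \eqref{sparse}, and let $\sigma$ be the restriction of the resulting measure to $(-2,2)$. Since $N_{j+1}/N_j\to\infty$, $v_j\to0$ and $\sum v_j^2=\infty$, $\sigma$ is singular continuous \cite[Theorem 1.7]{KLS}. It is flat on $(-2,2)$ by Corollary \ref{cor1} and Theorem \ref{thm1}(i).

Write $\sigma=\sum_k\sigma|_{C_k}$ with disjoint compact Lebesgue null sets $C_k\subset(-2,2)$. Choose $\delta_k>0$ so that the $\delta_k$-neighborhood of $C_k$ has length at most $2^{-k}$, and put $\eps_k=\inf_{|y|\le2}\sigma(I(y,\delta_k))>0$. Choose $\mu_k$, supported on a finite subset of $C_k$, so that $|\mu_k(J)-\sigma(J\cap C_k)|\le2^{-k}\eps_k$ for all intervals $J$, and let $\mu=\sum\mu_k$. By the Borel-Cantelli lemma, almost every $x\in(-2,2)$ lies in no $C_k$ and has $\dist(x,C_k)\ge\delta_k$ for all large $k$. For such $x$ and intervals $J\subset I(x,r)$,
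\[
|\mu(J)-\sigma(J)|\le\sum_{k:\ \dist(x,C_k)<r}2^{-k}\eps_k=o\big(\sigma(I(x,r))\big),\qquad r\downarrow0.
\]
So $\mu$ is flat a.e.\ on $[-2,2]$, which is therefore its support, and $r\log\mu(I(x,r))\to0$ for a.e.\ $x\in[-2,2]$. By a criterion of Stahl and Totik \cite[Section 4.2]{ST}, the last property implies that $\mu$ is regular, and hence $\nu_n\to\rho_0(x)dx$. Normalize $\mu$ and apply Theorem \ref{thm1}(ii).
\end{proof}

The idea behind Theorem \ref{thm1}(ii) is to read off the unknown scale $r$ from the growth of $P(z)=K_n(z,x)/K_n(x,x)$ along the vertical line through $x$. At heights that are large multiples of $r$, the slope of $\log|P|$ is close to $\pi/r$. At small fixed heights it is close to $\pi n\nu'(x)$. To compare the two slopes we bound $\log|P|$ below by $0$ and above by $n$ times the Green function of a fixed compact set, in both cases up to logarithmic errors. The compact set will in general contain no interval. The required bound on it comes from an inequality of Nikolskii type for polynomials with real zeros, Lemma \ref{nik}, which takes the place of the Szeg\H{o} condition.

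Section 2 contains preliminaries. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 3 and 4.

\section{Preliminaries}

We write $\bbC_+$ for the open upper half-plane, $\br{z}=(1+|z|^2)^{1/2}$ and $k_n(z)=K_n(z,\bar z)$, and we assume $n\ge2$. The letters $c,C$ denote positive constants that may change from line to line. We often use
\begin{equation}\label{peetre}
\br{s-t}^{-2}\le2\br{t}^2\br{s}^{-2},\qquad s,t\in\bbR.
\end{equation}
A nonnegative harmonic function on $\bbC_+$ has the form $H(t+iy)=Ay+\int\frac{y\,d\sigma(s)}{(s-t)^2+y^2}$ with $A\ge0$ and $\sigma\ge0$. Hence
\begin{equation}\label{harm}
\frac{H(t+iy)}y\text{ is nonincreasing in }y,\qquad H(t+iy)\le2\br{\tfrac{t-x}y}^2H(x+iy).
\end{equation}

We need three facts from potential theory (see \cite{Ransford}). The first is P\'olya's inequality: if $Q$ is monic of degree $d\ge1$, then $\{u\in\bbR:|Q(u)|\le h^d\}$ has length at most $4h$. Next, let $E\subset\bbR$ be compact and of positive length, with equilibrium measure $\omega_E$. Its Green function $G_E(z)=\int\log|z-t|\,d\omega_E(t)-\log\operatorname{cap}E$ is positive and harmonic on $\bbC_+$, and the Bernstein-Walsh inequality states that $|Q(z)|\le e^{nG_E(z)}\max_E|Q|$ if $\deg Q\le n$. Finally, $G_E=0$ a.e.\ on $E$, and $\partial_yG_E$ is $\pi$ times the Poisson integral of $\omega_E$. So Fatou's theorem gives
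\begin{equation}\label{green}
\lim_{y\downarrow0}G_E(x+iy)/y=\pi\omega_E'(x)<\infty\qquad\text{for a.e. }x\in E.
\end{equation}

Next we recall some properties of the CD kernel \cite{Freud,SimonCD}. For real $t$,
\begin{equation}\label{extr}
\frac1{k_n(t)}=\min\Big\{\int|Q|^2d\mu:\ \deg Q<n,\ |Q(t)|=1\Big\},
\end{equation}
and the minimum is attained at $K_n(\cdot,t)/k_n(t)$. By the CD formula,
\[
B_t(z):=(z-t)K_n(z,t)=a_n\big(p_n(z)p_{n-1}(t)-p_{n-1}(z)p_n(t)\big).
\]
The zeros of $B_t$ are real and simple, and we denote their set by $Z_n(t)$. It is the level set through $t$ of $p_n/p_{n-1}$, a function which increases between its poles. Hence the numbers of points of $Z_n(t)$ and of $Z_n(t')$ in any interval differ by at most one. Integrating over the superlevel sets of the summand, we get
\begin{equation}\label{interlace}
\Big|\sum_{y\in Z_n(t)}\br{\tfrac{y-u}r}^{-2}-\sum_{y\in Z_n(t')}\br{\tfrac{y-u}r}^{-2}\Big|\le1,\qquad u\in\bbR,\ r>0.
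\end{equation}
Note that the zero set of $p_n$ is one of the sets $Z_n(t')$. For $y<y'$ in $Z_n(t)$, the Markov-Stieltjes inequalities state that
\begin{equation}\label{ms}
\sum_{s\in Z_n(t)\cap(y,y')}\frac1{k_n(s)}\le\mu((y,y'))\le\mu([y,y'])\le\sum_{s\in Z_n(t)\cap[y,y']}\frac1{k_n(s)}.
\end{equation}
There is a real combination $\widetilde B$ of $p_n$ and $p_{n-1}$ with $B_t(z)\widetilde B(z')-\widetilde B(z)B_t(z')=(z-z')K_n(z,z')$. Taking $z'=\bar z$ shows that
\begin{equation}\label{herg}
\frac{k_n(z)\im z}{|B_t(z)|^2}=-\im\frac{\widetilde B(z)}{B_t(z)}\quad\text{is positive and harmonic on }\bbC_+.
\end{equation}

As in \cite{Breuer} we shall use variation of parameters, but we vary the energy rather than the coefficients (compare \cite{Breuer21,ELS}). By a solution at $z$ we mean a sequence $(u_j)_{j\ge-1}$ obeying the recursion \eqref{rec}. Put $W_j(u,v)=a_j(u_jv_{j-1}-u_{j-1}v_j)$. If $u$ and $v$ are solutions at $z$ and $z'$, then
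\begin{equation}\label{wr}
W_{j+1}(u,v)-W_j(u,v)=(z-z')u_jv_j.
\end{equation}
For $x\in\bbR$ and $\zeta\in\bbC_+$ let
\begin{equation}\label{phi}
\phi_j=\frac{q_j(x)+\zeta p_j(x)}{\sqrt{2\im\zeta}},\qquad\text{so that }W_j(\phi,\bar\phi)=-i.
\end{equation}
Given a solution $u$ at $x+h$, define $A_j\in\bbC^2$ by $u_l=A_{j,1}\phi_l+A_{j,2}\bar\phi_l$ for $l=j-1,j$. Then $A_{j,1}=iW_j(u,\bar\phi)$ and $A_{j,2}=-iW_j(u,\phi)$. By \eqref{wr}, $A_n=M_n(h)A_0$, where
\[
M_n(h)=(1+h\Phi_{n-1})\cdots(1+h\Phi_0),\qquad
\Phi_j=i\begin{pmatrix}|\phi_j|^2&\bar\phi_j^2\\-\phi_j^2&-|\phi_j|^2\end{pmatrix}.
\]
We have $\|\Phi_j\|=2|\phi_j|^2$ and $\det M_n=1$. Moreover $M_n$ has the form $\left(\begin{smallmatrix}\alpha&\beta^*\\\beta&\alpha^*\end{smallmatrix}\right)$, where $f^*(h)=\overline{f(\bar h)}$. Applying \eqref{wr} to $u$ and $\bar u$ gives
\begin{equation}\label{energy}
iW_n(u,\bar u)=|A_{n,1}|^2-|A_{n,2}|^2=|A_{0,1}|^2-|A_{0,2}|^2-2\im h\sum_{j=0}^{n-1}|u_j|^2.
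\end{equation}
Let $\mathbf e=(1,-1)^T$. The solution $p_j(x+h)$ has $A_0=\mathbf e/(i\sqrt{2\im\zeta})$, so the CD formula becomes
\[
(h-h')K_n(x+h,x+h')=\frac i{2\im\zeta}\det\big(M_n(h)\mathbf e,\,M_n(h')\mathbf e\big).
\]
Now let $x$, $\zeta$ and $r>0$ depend on $n$. If $M_n(rz)\to\diag(e^{i\kappa z},e^{-i\kappa z})$ locally uniformly on $\bbC$, it follows that
\begin{equation}\label{tosine}
r\im\zeta\;K_n(x+rz,x+rz')\to\frac{\sin\kappa(z-z')}{z-z'}
\end{equation}
locally uniformly on $\bbC^2$. (Near the diagonal, use the maximum principle.)

Let $m(z)=\int\frac{d\mu(t)}{t-z}$. When $X$ is a single point, the limits in the next lemma are due to \cite{ELW}. We need a uniform version, so we include a proof. It follows the compactness approach of \cite{ELS}, with a direct identification of the limit in place of de Branges' theorem. A similar expression for the scale appears in \cite{ELY}.

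\begin{lemma}\label{implicit}
Let $\mu$ be uniformly flat on $X$. There are numbers $r=r_n(x)\in(0,C/n]$ such that, uniformly for $x\in X$ and $z,z'$ in compact subsets of $\bbC$,
\begin{equation}\label{sine}
\frac{K_n(x+rz,x+rz')}{k_n(x)}\to\frac{\sin\pi(z-z')}{\pi(z-z')},
\end{equation}
\begin{equation}\label{mass}
k_n(x)\,r\im m(x+ir)\to\pi,\qquad k_n(x)\,\mu(I(x,r))\to2.
\end{equation}
Moreover, $r\sum_{j=0}^{n-1}|\phi_j|^2=\pi$ for the solution \eqref{phi} with $\zeta=m(x+ir)$.
\end{lemma}

\begin{proof}
As $r\downarrow0$, the measures $2\mu(x+r\,\cdot)/\mu(I(x,r))$ tend vaguely to Lebesgue measure, uniformly on $X$. There is $s_1$ with $\mu(I(x,2s))\le3\mu(I(x,s))$ for $x\in X$ and $s\le s_1$, and $\inf_{x\in\supp\mu}\mu(I(x,s_1))>0$. So these measures give mass at most $CL^{\log_23}$ to $(-L,L)$ for $L\ge1$, and we may pass to the limit in integrals of continuous functions that are $O(t^{-2})$. Using the functions $\frac1{1+t^2}$ and $\frac1{t-z}-\frac1{t-i}$, we get for each $z\in\bbC_+$, uniformly on $X$,
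\begin{equation}\label{mlim}
\frac{r\im m(x+ir)}{\mu(I(x,r))}\to\frac\pi2,\qquad \eps(z):=\frac{m(x+rz)-m(x+ir)}{2i\im m(x+ir)}\to0.
\end{equation}

Fix $n$ and $x$, take $\zeta=m(x+ir)$, and consider the continuous function $r\mapsto r\sum_{j=0}^{n-1}|\phi_j|^2$. Since $1=|W_j(\phi,\bar\phi)|\le a_j(|\phi_j|^2+|\phi_{j-1}|^2)$ and the $a_j$ are bounded, it is at least $cnr$. For $r=2^{-l}$, \eqref{mlim} with $z=i/2$ shows that $|\zeta|$ and $1/\im\zeta$ are at most $e^{o(l)}$, so the function tends to zero along this sequence. Hence it takes the value $\pi$ at some $r=r_n(x)\le C/n$.

With this choice, $\|M_n(rz)\|\le e^{2\pi|z|}$. Let $\left(\begin{smallmatrix}\alpha&\beta^*\\\beta&\alpha^*\end{smallmatrix}\right)$ be a locally uniform limit of $M_n(rz)$ along a sequence $n\to\infty$, $x=x_n\in X$. Then $\alpha\alpha^*-\beta\beta^*=1$, $\alpha(0)=1$ and $\alpha'(0)=i\pi$. If $\im z\le0$, then \eqref{energy} with $A_0=(1,0)^T$ gives $|\alpha(z)|\ge1$. If $\im z>0$, consider
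\[
u_j=\frac{q_j(x+rz)+m(x+rz)p_j(x+rz)}{\sqrt{2\im\zeta}}=\frac1{\sqrt{2\im\zeta}}\int\frac{p_j(t)\,d\mu(t)}{t-x-rz},\qquad j\ge0.
\]
This solution is square summable, so the quantity \eqref{energy} decreases to zero and is nonnegative. It has $A_0=(1,0)^T+\eps(z)\mathbf e$, so in the limit $|\alpha(z)|\ge|\beta(z)|$. As $\alpha$ and $\beta$ have no common zero, $\alpha(z)\ne0$.

Thus $\alpha$ is a zero-free entire function of exponential type, and so $\alpha(z)=e^{i\pi z}$. Then $\beta\beta^*=0$, so $\beta=0$. Now \eqref{tosine} and \eqref{mlim} give \eqref{sine} and \eqref{mass}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Iterating the definition of $F_D$ gives
\begin{equation}\label{doub}
\mu(I(v,s))\le D(s/s')^{\log_2D}\mu(I(v,s')),\qquad v\in F_D,\ 0<s'\le s.
\end{equation}
We shall work at points $t$ around which $F_D$ is dense, in the sense that
\begin{equation}\label{dense}
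|F_D\cap(t-s,t)|\ge\frac s2\quad\text{and}\quad|F_D\cap(t,t+s)|\ge\frac s2\qquad\text{for }0<s\le s_0.
\end{equation}
For measures that are doubling on an interval, the order of magnitude of $k_n$ is known from \cite{MT,Varga}. The next lemma needs no interval, and it involves a local count of zeros instead of the degree.

\begin{lemma}\label{nik}
Let $t$ satisfy \eqref{dense}. Let $P$ be a polynomial with $P(t)=1$ whose zeros $t+y_j$ are all real, and put $\Lambda(s)=\sum_j\br{y_j/s}^{-2}$. Then
\[
\mu(I(t,s))\le C(1+\Lambda(s))^C\int P^2d\mu,\qquad0<s\le s_0,
\]
where $C$ depends only on $D$.
\end{lemma}

\begin{proof}
We may assume $t=0$. Let
\[
f(\sigma)=\log|P(i\sigma)|=\sum_j\log\br{\sigma/y_j},\qquad\text{so that }\sigma f'(\sigma)=\Lambda(\sigma).
\]
We claim that for each $\sigma\in(0,s_0]$ there is $v\in F_D\cap I(0,\sigma)$ such that
\begin{equation}\label{claim}
\log|P|\ge f(\sigma)-20\Lambda(\sigma)\ \text{ on }I(v,\delta),\qquad\delta=\frac\sigma{16(1+5\Lambda(\sigma))}.
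\end{equation}

Call $y_j$ near if $|y_j|\le2\sigma$, and far otherwise. Split $f(\sigma)$ and $\Lambda(\sigma)$ accordingly. Since \eqref{dense} is two-sided, we may assume after a reflection that $\sum_{\rm far}1/y_j\le0$. For $0\le u\le\sigma$, the inequality $\log(1-\xi)\ge-\xi-\xi^2$, valid for $|\xi|\le\frac12$, gives
\[
\sum_{\rm far}\log\Big|1-\frac u{y_j}\Big|\ge-\sum_{\rm far}\frac{\sigma^2}{y_j^2}\ge f_{\rm far}-\frac32\sum_{\rm far}\frac{\sigma^2}{y_j^2}\ge f_{\rm far}-2\Lambda_{\rm far}.
\]
The number $d$ of near zeros is at most $5\Lambda_{\rm near}$. The set
\[
\Omega=\Big\{u\in\bbR:\ \prod_{\rm near}|u-y_j|<(\sigma/16)^d\Big\}
\]
consists of at most $d$ intervals, and $|\Omega|\le\sigma/4$ by P\'olya's inequality. For near zeros $\br{\sigma/y_j}\le\sqrt5\,\sigma/|y_j|$. So for real $u\notin\Omega$,
\[
\sum_{\rm near}\log\Big|1-\frac u{y_j}\Big|\ge\sum_{\rm near}\log\frac\sigma{16|y_j|}\ge f_{\rm near}-d\log(16\sqrt5)\ge f_{\rm near}-20\Lambda_{\rm near}.
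\]
The points of $(0,\sigma)$ within distance $\delta$ of $\Omega\cup\{0,\sigma\}$ form a set of length at most $\sigma/4+2\delta(d+1)\le3\sigma/8$. By \eqref{dense}, some $v\in F_D\cap(0,\sigma)$ lies outside this set. This proves \eqref{claim}.

Now let $\sigma$ be the largest number in $(0,s]$ with $20\Lambda(\sigma)\le1+f(\sigma)$. It exists because $\Lambda(0+)=0$. If $\sigma<s$, then $20yf'(y)>1+f(y)$ on $(\sigma,s]$, and integration gives
\[
(s/\sigma)^{1/20}\le1+f(s)<20\Lambda(s).
\]
Since $\Lambda$ is nondecreasing, in either case $s/\delta\le16(1+20\Lambda(s))^{21}$. By \eqref{claim}, $|P|\ge e^{-1}$ on $I(v,\delta)$, so $\mu(I(v,\delta))\le e^2\int P^2d\mu$. As $I(0,s)\subset I(v,2s)$, the lemma follows from \eqref{doub}.
\end{proof}

Call a compact set $X$ \emph{admissible} if $\mu$ is uniformly flat on $X$ and there are $D$, $s_0$ and a compact set $E$ of positive length such that
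\begin{enumerate}
\item[(A1)] $X\subset E\subset F_D$, and every $t\in E$ satisfies \eqref{dense};
\item[(A2)] as $y\downarrow0$, $G_E(x+iy)/y$ converges uniformly on $X$ to a finite limit $g(x)$.
\end{enumerate}
In that case $g$ is continuous on $X$, and $G_E(x+iy)\le g(x)y$ by \eqref{harm}.

\begin{lemma}\label{bounds}
Let $X$ be admissible. For $x\in X$ put $r=r_n(x)$ and $P(z)=K_n(z,x)/k_n(x)$. There are constants $c,C,d$ such that for all large $n$ and all $x\in X$ we have $r\ge c/n$ and
\begin{equation}\label{two}
-C-3\log\frac{|z-x|}r\le\log|P(z)|\le nG_E(z)+C+d\log\frac{|z-x|}r,\qquad\im z\ge r.
\end{equation}
\end{lemma}

\begin{proof}
For real $t$ write $\lambda(t)=\br{(t-x)/r}$. We begin with the upper bound. By $\frac\xi{1+\xi}\le\log(1+\xi)$ and \eqref{sine},
\[
\sum_{y\in Z_n(x)}\br{\tfrac{y-x}r}^{-2}\le1+2\log|P(x+ir)|\le C.
\]
Hence, by \eqref{interlace} and \eqref{peetre}, $\sum_{y\in Z_n(t)}\br{(y-t)/r}^{-2}\le C\lambda(t)^2$ for every real $t$. For $t\in E$, apply Lemma \ref{nik} to $K_n(\cdot,t)/k_n(t)$ with $s=r$. Using \eqref{extr}, then \eqref{doub} at $t$, and then \eqref{mass}, we obtain
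\[
k_n(t)\le\frac{C\lambda(t)^C}{\mu(I(t,r))}\le\frac{C\lambda(t)^{2d}}{\mu(I(x,r))}\le C\lambda(t)^{2d}k_n(x)
\]
for some integer $d\ge1$ depending only on $D$. By the Cauchy-Schwarz inequality, $|P|\le C\lambda^d$ on $E$.

By \eqref{sine} and Hurwitz's theorem, $P$ has zeros $x+r\xi_j$, $1\le j\le d$, with $\xi_j\to j$ uniformly on $X$. Define a polynomial $Q$ by
\[
Q(x+rz)=\frac{P(x+rz)}{(z-\xi_1)\cdots(z-\xi_d)}.
\]
It is bounded for $|z|\le d+1$ by \eqref{sine} and the maximum principle. On the rest of $E$ it is bounded because $|P|\le C\lambda^d$. The Bernstein-Walsh inequality gives $|Q|\le Ce^{nG_E}$, and the upper bound in \eqref{two} follows.

Evaluating that bound at $z=x+iRr$, with $R\ge1$ fixed, gives
\[
\log\frac{\sinh\pi R}{\pi R}+o(1)\le nrR\max_Xg+C+d\log R.
\]
Choosing $R$ large, we find that $nr\ge c$.

We turn to the lower bound. Let $\supp\mu\subset[-L,L]$, let $l\in\{n-1,n\}$ be odd, and let $T_l$ be the Chebyshev polynomial of the first kind. For $|t|\le L$ consider the polynomial $v\mapsto T_l(\xi)/(l\xi)$, where $\xi=(v-t)/(2L)$. It has modulus $1$ at $t$. On $[-L,L]$ its modulus is at most $\min(1,1/|l\xi|)\le C\br{(v-t)/r}^{-1}$, because $nr\ge c$. By \eqref{extr}, \eqref{peetre} and \eqref{mass},
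\[
\frac1{k_n(t)}\le C\int\br{\tfrac{v-t}r}^{-2}d\mu(v)\le C\lambda(t)^2\,r\im m(x+ir)\le\frac{C\lambda(t)^2}{k_n(x)}.
\]
The zeros of every $p_j$ lie in $[-L,L]$. So $k_n(t)$ increases as $t$ moves away from this interval, and $k_n(t+ir)\ge k_n(t)$. Therefore $k_n(t+ir)\ge c\lambda(t)^{-2}k_n(x)$ for all real $t$.

Now apply the second inequality in \eqref{harm} to the function \eqref{herg} formed with $B_x(z)=k_n(x)(z-x)P(z)$. Since $|t+ir-x|=r\lambda(t)$, this gives
\[
\frac{k_n(t+ir)}{\lambda(t)^2|P(t+ir)|^2}\le2\lambda(t)^2\frac{k_n(x+ir)}{|P(x+ir)|^2}\le C\lambda(t)^2k_n(x),
\]
where the last step uses \eqref{sine}. Hence $|P(t+ir)|\ge c\lambda(t)^{-3}$, which is the lower bound in \eqref{two} on the line $\im z=r$. It extends to the half-plane by the maximum principle for $(z-x)^{-3}P(z)^{-1}$.
\end{proof}

\begin{lemma}\label{scale}
Let $X$ be admissible. Let $n\to\infty$ along a sequence for which $\nu_n\to\nu$, and let $x_n\to x$ in $X$. Then $\nu'(x)$ exists, lies in $(0,\infty)$, and
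\[
\frac1{nr_n(x_n)}\to\nu'(x).
\]
\end{lemma}

\begin{proof}
Let $r$ and $P$ be as in Lemma \ref{bounds}, for the point $x_n$. Since $c\le nr\le C$, it suffices to assume that $1/(nr)\to\ell\in(0,\infty)$ and to prove that $\nu'(x)=\ell$. By \eqref{two} we may also assume that $\frac1n\log|P|$ converges locally uniformly on $\bbC_+$ to a harmonic function $\gamma\ge0$. The zero set of $P$ is $Z_n(x_n)\setminus\{x_n\}$, so \eqref{interlace} gives
\begin{equation}\label{dgamma}
\partial_y\gamma(t+iy)=\int\frac{y\,d\nu(s)}{(s-t)^2+y^2}.
\end{equation}

By \eqref{two}, the functions
\begin{align*}
H_-(z)&=\log|P(z)|+C+3\log(|z-x_n|/r),\\
H_+(z)&=nG_E(z)-\log|P(z)|+C+d\log(|z-x_n|/r)
\end{align*}
are nonnegative and harmonic for $\im z>r$. Fix $\eta>0$ and $R>2$. The monotonicity in \eqref{harm}, applied in this half-plane, shows that for large $n$
\[
\frac{H_\pm(x_n+i\eta)}{n(\eta-r)}\le\frac{H_\pm(x_n+iRr)}{(R-1)nr}.
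\]
As $n\to\infty$, we have $\log|P(x_n+iRr)|\to\pi R+O(\log R)$ by \eqref{sine}, and $G_E(x_n+iRr)/r\to Rg(x)$ by (A2). Also $\log(\eta/r)=O(\log n)$. Letting first $n\to\infty$ and then $R\to\infty$, we get
\[
\frac{\gamma(x+i\eta)}\eta\le\pi\ell,\qquad\frac{G_E(x+i\eta)-\gamma(x+i\eta)}\eta\le g(x)-\pi\ell.
\]
By (A2), it follows that $\gamma(x+i\eta)/\eta\to\pi\ell$ as $\eta\downarrow0$.

The nonnegative harmonic functions $\gamma_\eta(z)=\gamma(x+\eta z)/\eta$ therefore satisfy $\gamma_\eta(iy)\to\pi\ell y$ for all $y>0$. They form a normal family. For any limit $H$ the ratio $H(iy)/y$ is constant, so the measure in the integral representation of $H$ vanishes. Thus $\gamma_\eta(z)\to\pi\ell\im z$, and $\partial_y\gamma_\eta\to\pi\ell$ locally uniformly. By \eqref{dgamma}, the Poisson integrals of the measures $\nu(x+\eta\,\cdot)/\eta$ converge to the constant $\ell$. Hence these measures converge vaguely to $\ell\,dt$, and $\nu'(x)=\ell$.
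\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
(i) We combine \eqref{univ} with the Markov-Stieltjes inequalities, whose use in this subject we take from \cite{Lub2}. Let $\tau=n\rho(x)$. By Hurwitz's theorem, the points of $\tau(Z_n(x)-x)$ converge locally to the integers, with one point for each integer. At the corresponding points $y\in Z_n(x)$ we have $k_n(y)/k_n(x)\to1$. So \eqref{ms} gives, for each $M$ and all large $n$,
\[
\big|k_n(x)\,\mu((x+a/\tau,x+b/\tau))-(b-a)\big|\le4,\qquad-M\le a<b\le M.
\]
In particular $x\in\supp\mu$. Fix a large $R$, and for small $r$ take $n=\lceil R/(r\rho(x))\rceil$, so that $\tau r\to R$. For small enough $r$, the quotient in \eqref{flat} is then $\frac{R(b-a)+O(1)}{2R+O(1)}$ with absolute implied constants. Since $R$ is arbitrary, $\mu$ is flat at $x$.

(ii) If $\{x\}$ is admissible, then $x$ has the stated property. Indeed, Lemma \ref{scale} turns \eqref{sine} into \eqref{univ} and, in view of \eqref{flat}, turns \eqref{mass} into \eqref{chr}. It remains to show that $\{x\}$ is admissible for almost every flat point $x$.

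Every flat point belongs to $F_D$ for some $D\in\bbN$. The set $F_D$ is Borel, since rational $s$ suffice in its definition. By the Lebesgue density theorem and inner regularity, it is, up to a null set, a countable union of compact sets $E$ of positive length, on each of which \eqref{dense} holds with some $s_0=s_0(E)$. By \eqref{green}, (A2) holds with $X=\{x\}$ for a.e.\ $x$ in each of these sets.

(iii) Take for $E$ a compact interval centered at $x$ in the interior of $F_D$. The Green function of an interval extends harmonically from $\bbC_+$ across the interior of the interval. So (A2) holds for any compact subset $X$ of that interior, and $\{x\}$ is admissible.

(iv) If \eqref{univ} holds locally uniformly with a positive continuous $\rho$, the proof of (i) is locally uniform in $x$. Conversely, let $\mu$ be uniformly flat on compact subsets of $U$. Each of these subsets lies in some $F_D$, because the doubling inequality holds on it uniformly for small $s$, and $\inf_{v\in\supp\mu}\mu(I(v,s))>0$ for each $s>0$. As in (iii), every compact interval $X\subset U$ is admissible. By Lemma \ref{scale}, $1/(nr_n(x_n))\to\nu'(x)$ whenever $x_n\to x$ in $X$, along any subsequence. Therefore $\nu'$ is continuous on $X$ and $1/(nr_n)\to\nu'$ uniformly there. Together with \eqref{sine}, this completes the proof.
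\end{proof}

\section{Proof of Theorem \ref{thm2}}

By a block we mean a finite set $\Gamma$ of consecutive nonnegative integers. For the solution \eqref{phi} put
\[
S(\Gamma)=\sum_{j\in\Gamma}|\phi_j|^2,\qquad T(\Gamma)=\sum_{j\in\Gamma}\phi_j^2.
\]

\begin{lemma}\label{avg}
Let $\kappa>0$, and let $x$ and $\zeta$ depend on $n$. Suppose that $S(\Gamma)=\kappa|\Gamma|+o(n)$ and $T(\Gamma)=o(n)$, uniformly over blocks $\Gamma\subset[0,n)$. Then, locally uniformly in $a,b\in\bbC$,
\[
\frac{K_n(x+\frac an,x+\frac bn)}{K_n(x,x)}\to\frac{\sin\kappa(b-a)}{\kappa(b-a)}.
\]
\end{lemma}

\begin{proof}
Split $[0,n)$ into $L$ blocks of length $n/L+O(1)$. On each of them $\frac1n\sum\Phi_j\to\frac{i\kappa}L\diag(1,-1)$ and $\frac1n\sum\|\Phi_j\|\to\frac{2\kappa}L$. For bounded $z$, the corresponding factor of $M_n(z/n)$ is therefore $1+\frac{i\kappa z}L\diag(1,-1)+O(L^{-2})+o(1)$. Multiplying these factors gives $M_n(z/n)=\diag(e^{i\kappa z},e^{-i\kappa z})+O(1/L)+o(1)$. Since $L$ is arbitrary, \eqref{tosine} applies.
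\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $x=2\cos\theta$ with $0<\theta<\pi$, and let $\kappa=1/(2\sin\theta)=\pi\rho_0(x)$. Put
\[
g_{jk}=p_j(x)q_k(x)-p_k(x)q_j(x),\qquad\Delta(\Gamma)=\sum_{j,k\in\Gamma,\ j<k}g_{jk}^2.
\]
As a function of $k$, $g_{jk}$ is the solution at $x$ with $g_{jj}=0$ and $g_{j,j+1}=1/a_{j+1}$. So for $k>j$,
\begin{equation}\label{transfer}
g_{jk}=-(Y_k\cdots Y_{j+1})_{12},\qquad Y_l=\frac1{a_l}\begin{pmatrix}x-b_l&-1\\a_l^2&0\end{pmatrix}.
\end{equation}
Since $|\phi_j\bar\phi_k-\phi_k\bar\phi_j|=|g_{jk}|$, Lagrange's identity gives, for every $\zeta\in\bbC_+$,
\begin{equation}\label{lagr}
\Delta(\Gamma)=S(\Gamma)^2-|T(\Gamma)|^2.
\end{equation}
If $|\Gamma|\ge2$, the quadratic $\zeta\mapsto\sum_\Gamma(q_j+\zeta p_j)^2$ has discriminant $-4\Delta(\Gamma)<0$, and so has a root in $\bbC_+$. Thus $\sqrt{\Delta(\Gamma)}=\min_\zeta S(\Gamma)$, and $\sqrt\Delta$ is superadditive.

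For the free parameters $a_l\equiv1$, $b_l\equiv0$, the choice $\zeta=-e^{-i\theta}$ gives $\phi_j=-\sqrt\kappa\,e^{-i(j+1)\theta}$. In that case $\sqrt{\Delta(\Gamma)}=\kappa|\Gamma|+O(1)$ by \eqref{lagr}. If $a_l\to1$ and $b_l\to0$, then by \eqref{transfer} the same estimate, with a constant independent of $L$, holds for all sufficiently distant blocks of a fixed length $L$. Since $L$ is arbitrary, superadditivity gives
\begin{equation}\label{lower}
S(\Gamma)\ge\sqrt{\Delta(\Gamma)}\ge\kappa|\Gamma|-o(n),\qquad\Gamma\subset[0,n).
\end{equation}
This is uniform in $\Gamma$ and $\zeta$, and in $x$ on compact subsets of $(-2,2)$.

(i) Assume \eqref{crit}, which says that $\sqrt{\Delta([0,n))}=\kappa n+o(n)$. Choose $\zeta$ to minimize $S([0,n))$. Applying \eqref{lower} to a block $\Gamma$ and to the at most two blocks of its complement in $[0,n)$, we get
\begin{equation}\label{equi}
S(\Gamma)=\kappa|\Gamma|+o(n)\qquad\text{uniformly over blocks }\Gamma\subset[0,n).
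\end{equation}
Then $T(\Gamma)=o(n)$ by \eqref{lagr} and \eqref{lower}, and Lemma \ref{avg} gives \eqref{free}.

Conversely, assume \eqref{free} at $x$. By Theorem \ref{thm1}(i), Lemma \ref{implicit} applies to $X=\{x\}$. Locating the first zero of $K_n(\cdot,x)$ to the right of $x$ by means of \eqref{sine} and by means of \eqref{free}, we find that $nr_n(x)\to1/\rho_0(x)$. So for $\zeta=m(x+ir_n(x))$ we have $S([0,n))=\pi/r_n(x)=\kappa n+o(n)$. With \eqref{lower}, this gives \eqref{crit}.

(ii) Let $x$ range over a compact subset of $(-2,2)$. The free matrix $Y_l$ is an isometry for a norm that is uniformly equivalent to the Euclidean one. So if $g^0_{jk}$ denotes the free value of $g_{jk}$, then $g^0_{jk}$ is bounded and, by \eqref{transfer},
\[
|g_{jk}-g^0_{jk}|\le C\Big(\exp\Big(C\sum_{l=j+1}^n(|a_l-1|+|b_l|)\Big)-1\Big),\qquad j<k<n.
\]
For fixed $\eps>0$, the right side tends to zero uniformly for $j\ge\eps n$. For all $j$, the exponent is at most $C'+\frac14\log\frac n{j+1}$, so the pairs with $j<\eps n$ contribute $O(\sqrt\eps\,n^2)$ to $\Delta([0,n))$. Hence \eqref{crit} holds uniformly in $x$. The first half of the proof of (i) now applies along any convergent sequence of points $x_n$, and this gives uniform convergence in \eqref{free}.

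(iii) Fix $x$ and a small $\delta>0$. Choose $n_l$ with $n_{l+1}>8n_l$ and $\sum_{k=n_l}^{2n_l}c_k\ge\delta$. Let $b_k=0$ outside the intervals $[n_l,2n_l]$. On these intervals choose $|b_k|\le c_k$ so that
\[
\sum_{k=n_l}^{2n_l}|b_k|=\delta,\qquad\Big|\sum_{k=n_l}^{2n_l}b_ke^{-2ik\theta}\Big|\ge\frac\delta2.
\]
The second condition can be met by a choice of signs, since $|\cos|+|\sin|\ge1$.

Suppose that \eqref{free} holds at $x$. By (i) and its proof, for $n=3n_l$ there is a solution $\phi$ satisfying \eqref{equi}. Define $U_k,V_k$ by $\phi_j=\sqrt\kappa\,(U_ke^{-ij\theta}+V_ke^{ij\theta})$ for $j=k-1,k$. Then $|U_k|^2-|V_k|^2=1$ by \eqref{phi}, and the recursion gives
\begin{equation}\label{uv}
V_k-V_{k-1}=i\kappa b_k\big(e^{-2i(k-1)\theta}U_{k-1}+V_{k-1}\big),\qquad|U_k-U_{k-1}|=|V_k-V_{k-1}|.
\end{equation}
On each of the blocks $[n_l/2,n_l)$ and $[2n_l,3n_l)$ the pair $(U,V)$ is constant, so there $S(\Gamma)=\kappa(|\Gamma|+O(1))(1+2|V|^2)$. Thus \eqref{equi} forces $V_{n_l-1}\to0$ and $V_{2n_l}\to0$. On the other hand, summing \eqref{uv} over $n_l\le k\le2n_l$ gives
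\[
V_{2n_l}=i\kappa U_{n_l-1}\sum_{k=n_l}^{2n_l}b_ke^{-2i(k-1)\theta}+O(\delta^2)+o(1),
\]
with an implied constant depending only on $x$. So $\liminf|V_{2n_l}|\ge\kappa\delta/2-C\delta^2$, a contradiction if $\delta$ is small enough.
\end{proof}

\begin{remark*}
Here is the example announced after Theorem \ref{thm1}. Let $s_j=\sin\sqrt j$, and take $b_n\equiv0$, $a_{2j-1}=1$ and $a_{2j}=e^{s_{j-1}-s_j}$. Then $a_n\to1$, so $\nu_n\to\rho_0(x)dx$. For $x=0$ and $\zeta=i$ the recursion gives $\phi_{2j}^2=-\frac12e^{2s_j}$ and $\phi_{2j+1}^2=\frac12e^{-2s_j}$. Since $\sqrt j$ is equidistributed modulo $2\pi$, Lemma \ref{avg} applies with
\[
\kappa=\frac1{4\pi}\int_0^{2\pi}e^{2\sin t}\,dt>\frac12=\pi\rho_0(0).
\]
Thus $\mu$ is flat at $0$ by Theorem \ref{thm1}(i), but the local density of zeros there is not $\nu'(0)$, and \eqref{free} fails.
\end{remark*}

\end{document}
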